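\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hC}{\widehat{\mathbb{C}}}
\newcommand{\Sone}{\mathbb{S}^1}
\newcommand{\J}{\mathcal{J}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Schwarz reflections and invariant curves]{Schwarz Reflections and Invariant Curves: Analytic Degenerate Herman Rings Are Round}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe all analytic Jordan curves that are invariant under a rational map and meet its Julia set. Apart from piecewise straight curves for Latt\`es maps, each of them comes from a round circle by exchanging the two factors in a decomposition of an iterate. We deduce that an analytic Jordan curve on which a rational map acts as a homeomorphism is a round circle or lies in a rotation domain. Thus every analytic degenerate Herman ring is round, and a rational map has at most one. This answers questions of Eremenko. The proof continues the Schwarz reflection of the curve to an antiholomorphic correspondence, and compares the mapping degrees of this correspondence with the measure of maximal entropy.
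\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{intro}

Invariant curves are among the oldest objects of iteration theory, and most of them are fractal. Two kinds of analytic ones are classical. A rational map with real coefficients preserves a round circle. A Siegel disk or a Herman ring is foliated by analytic curves on which the map is conjugate to an irrational rotation; we call these \emph{rotation curves}. Fatou closed his third memoir on iteration by naming the study of invariant analytic curves as a task for the future \cite{Fat20}. Closed invariant curves of entire functions were later treated by Azarina \cite{Aza89}, and the problem for rational maps was revived by Eremenko \cite{Ere12}.

Throughout the paper, $f$ is a rational map of degree $d\geq 2$ with Julia set $\J(f)$.

\subsection*{Degenerate Herman rings, and Eremenko's questions}

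By a \emph{degenerate Herman ring} of $f$ we mean a Jordan curve in $\J(f)$ that some iterate of $f$ maps homeomorphically onto itself. (We do not exclude round circles, as some authors do.) The unit circle is an example for a Blaschke product that restricts to a non-linearizable circle homeomorphism without periodic points. Eremenko asked whether an \emph{analytic} degenerate Herman ring can be anything other than a round circle, and how many of them a rational map can have \cite{Ere12}.

With less regularity, other examples exist. Yang constructed $C^\infty$ degenerate Herman rings that are neither round nor boundaries of rotation domains \cite{Yan24}. Lim obtained quasicircles of this kind as limits of Herman rings \cite{Lim25}. To our knowledge, the analytic case has remained open.

\subsection*{Curves arising from decompositions}

More is known when $f$ is not injective on the invariant analytic Jordan curve $C$. Eremenko proved that $C$ is then algebraic or $f$ is a Latt\`es map, provided that $C$ contains a repelling fixed point, no critical point, and no parabolic point \cite{Ere12}. He also found transcendental invariant curves for Latt\`es maps.

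There is a simple source of algebraic examples. If $\phi$ and $U$ are rational and $U\circ\phi$ preserves the unit circle $\Sone$, then $\phi\circ U$ preserves $\phi(\Sone)$. M\"uller showed that $\phi(\Sone)$ can be a Jordan curve that is not round, and that this cannot happen if $U\circ\phi$ is injective on $\Sone$ \cite{Mul15}. Pakovich's work on semiconjugacies \cite{Pak16,Pak23} leads to decompositions of this type for invariant curves that are already known to be algebraic, as long as $f$ is not a generalized Latt\`es map.

\subsection*{Main results}

Our first theorem answers both of Eremenko's questions.

\begin{thmx}\label{thmA}
Suppose that $f$ maps an analytic Jordan curve $C$ homeomorphically onto itself. Then $C$ is a round circle or a rotation curve. Moreover, $f$ has at most one analytic degenerate Herman ring, and if there is one, it is a round circle.
\end{thmx}

It is a consequence of a structure theorem in which nothing is assumed about injectivity, periodic points, or critical points.

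\begin{thmx}\label{thmB}
Let $C$ be an analytic Jordan curve that meets $\J(f)$ and satisfies $f(C)\subset C$. Then at least one of the following holds.
\begin{enumerate}
\item There are $n\geq1$ and rational maps $\phi,U$ such that $f^{\circ n}=\phi\circ U$, the map $U\circ\phi$ sends $\Sone$ into itself, and $\phi$ carries $\Sone$ diffeomorphically onto $C$.
\item $f$ is a Latt\`es map, and $C$ is a finite union of straight segments in its flat metric.
\end{enumerate}
\end{thmx}

A Jordan curve with $f(C)=C$ that misses $\J(f)$ is a rotation curve (Lemma~\ref{fatou_lem}). So Theorem~\ref{thmB} gives an answer to Fatou's problem for Jordan curves. It also shows that, for maps that are not Latt\`es, the mechanism behind M\"uller's examples is the only one.

For irrational rotation numbers, one analytic subarc is enough.

\begin{thmx}\label{thmC}
Let $C$ be a Jordan curve such that $f:C\to C$ is topologically conjugate to an irrational rotation. If $C$ contains an analytic arc, then $C$ is a round circle or a rotation curve.
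\end{thmx}

In particular, the non-round curves of Yang and Lim are nowhere analytic.

\subsection*{From Schwarz reflections to correspondences}

Our starting point is the link between Schwarz reflections and correspondences developed by Lyubich, Mazor and Mukherjee \cite[\S 2]{LMM24}. Let $\phi$ be a rational map that is univalent on the closed unit disk, and let $\eta(z)=1/\overline z$. The Schwarz reflection of the quadrature domain $\phi(\D)$ lifts under $\phi$ to the antiholomorphic correspondence
\begin{equation}\label{corr_eq}
\phi(w)=\phi(\eta(z)),
\end{equation}
which is generated by $\eta$ and the covering relation of $\phi$. Univalence puts only one point of each fiber of $\phi$ over $\phi(\D)$ inside the disk, and this imbalance governs the dynamics of the correspondence. In \cite{LMM24} it is used, together with surgery, to realize matings.

We use the same picture as an obstruction, and we need no surgery. The local Schwarz reflection of an invariant analytic curve commutes with $f$. We show that it is a branch of a correspondence of the form \eqref{corr_eq}. The commutation then forces both generators of this correspondence to preserve one probability measure. This is incompatible with the imbalance that comes from univalence.

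\subsection*{Proof ideas and organization of the paper}

In Section~\ref{model_sec}, we continue the graph of the Schwarz reflection to a Riemann surface $X$, on which $f$ induces a self-map $G$. The device of continuing a local conjugacy to a surface with a self-map appears in the work of Inou \cite{Ino11}; see also \cite{BE07}. If $C$ meets the Julia set, then $X$ is not hyperbolic. Since $X$ carries a reflection with a compact mirror, it turns out to be a sphere unless $f$ is a Latt\`es map.

In Section~\ref{factor_sec}, we split the resulting semiconjugacy $\phi$ into a factor of an iterate of $G$ and a map $\chi$ with at most three critical values. This step is due to Pakovich \cite{Pak16}, and we include a short proof. In Section~\ref{univalent_sec}, we show that $\chi$ is univalent on one side of the curve, and we count mass to conclude that $\chi$ is a M\"obius map.

Section~\ref{proofs_sec} removes the other factor when $f$ is injective on $C$, by M\"uller's parity argument \cite{Mul15}, and completes the proofs. Appendix~\ref{growth_app} contains a growth lemma needed in Section~\ref{model_sec}. Standard facts about rational dynamics can be found in \cite{Mil06a}.

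\section{Invariant curves and their correspondences}\label{model_sec}

\noindent\textbf{Notation.}
\begin{itemize}
\item $\D$ is the unit disk, and $\C^*=\C\setminus\{0\}$.
\item The \emph{sides} of a Jordan curve are the two components of its complement in $\hC$.
\end{itemize}

For Theorem~\ref{thmC}, we have to allow singular points for a while.

\begin{definition}
A Jordan curve $C\subset\hC$ is \emph{weakly analytic} if each of its points has a neighborhood in $C$ of the form $\gamma(I)$, where $\gamma$ is an injective real-analytic map on an open interval $I$. It is \emph{analytic} if the maps $\gamma$ can be chosen with non-vanishing derivative.
\end{definition}

We first dispose of curves in the Fatou set.

\begin{lemma}\label{fatou_lem}
A Jordan curve $C$ with $f(C)=C$ and $C\cap\J(f)=\emptyset$ is a rotation curve.
\end{lemma}

\begin{proof}
The curve lies in an invariant Fatou component. This is not an attracting or parabolic basin, because the sets $f^{\circ n}(C)=C$ do not shrink to a point. So it is a rotation domain. The orbit closure of any point of $C$, other than the center of a Siegel disk, is a rotation curve contained in $C$, and hence equal to $C$.
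\end{proof}

\subsection{Continuing the Schwarz reflection}

Let $\mathcal A$ be the set of irreducible germs of complex analytic curves in $\hC\times\hC$ that are not contained in a horizontal or vertical line. This is the classical space of function elements \cite[Chapter~I]{Wey55}. Puiseux parametrizations make $\mathcal A$ a Hausdorff complex manifold of dimension one. The map $\pi=(\pi_1,\pi_2):\mathcal A\to\hC\times\hC$ that sends a germ to its base point is holomorphic.

We will use the following \emph{lifting property}. Let $u:W\to\hC\times\hC$ be a holomorphic map on a connected Riemann surface, with both coordinates non-constant. Send $w\in W$ to the germ at $u(w)$ of the image of a small neighborhood of $w$. This defines a holomorphic map $\widetilde u:W\to\mathcal A$ with $\pi\circ\widetilde u=u$.

\begin{proposition}\label{model_prop}
Let $C$ be a weakly analytic Jordan curve with $f(C)\subset C$. There are a connected Riemann surface $X$, an antiholomorphic involution $\eta$ of $X$, a Jordan curve $S\subset X$, and non-constant holomorphic maps $\phi:X\to\hC$ and $G:X\to X$ with the following properties.
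\begin{enumerate}
\item $\phi\circ G=f\circ\phi$ and $G\circ\eta=\eta\circ G$.
\item $\eta$ fixes $S$ pointwise, $G(S)\subset S$, and $\phi:S\to C$ is a homeomorphism. If $C$ is analytic, then $\phi$ has no critical point on $S$.
\item $X$ is a component of $\mathcal A$, and $\pi\vert_X=(\phi,\overline{\phi\circ\eta})$. If $X$ is compact, then this map is injective outside a finite set.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the commuting maps
$$
F(x,y)=\bigl(f(x),\overline{f(\overline y)}\bigr),\qquad \iota(x,y)=(\overline y,\overline x)
$$
of $\hC\times\hC$. The map $F\circ\pi$ lifts to a holomorphic map $G:\mathcal A\to\mathcal A$. The map $\iota$ carries germs to germs, and so induces an antiholomorphic involution $\eta$ of $\mathcal A$ that commutes with $G$. We have $\pi_1\circ G=f\circ\pi_1$ and $\pi_2=\overline{\pi_1\circ\eta}$.

Let $x\in C$, and let $\gamma$ be a local parametrization of $C$ with $\gamma(0)=x$. Extend $\gamma$ holomorphically to a disk around $0$, and put $u(t)=(\gamma(t),\overline{\gamma(\overline t)})$. The germ $s(x):=\widetilde u(0)$ contains all points $(z,\overline z)$ with $z\in C$ close to $x$. Two distinct irreducible germs at a point have an isolated intersection. Hence $s(x)$ is the \emph{only} irreducible germ at $(x,\overline x)$ that contains a sequence of distinct points $(z_j,\overline{z_j})$ with $z_j\in C$ and $z_j\to x$.

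This characterization shows that $s(x)$ does not depend on $\gamma$, and that $s(\gamma(t))=\widetilde u(t)$ for small real $t$. So $s:C\to\mathcal A$ is continuous, and $\pi_1\circ s=\mathrm{id}$. Since $\iota(z,\overline z)=(z,\overline z)$ and $F(z,\overline z)=(f(z),\overline{f(z)})$, it also shows that $\eta\circ s=s$ and $G\circ s=s\circ f$.

Let $S=s(C)$, let $X$ be the component of $\mathcal A$ containing $S$, and let $\phi=\pi_1\vert_X$. Both $G$ and $\eta$ preserve $S$, and hence $X$. If $\gamma'(0)\neq0$, then $\phi$ is not critical at $s(x)$, because $\gamma=\phi\circ\widetilde u$. Finally, if $X$ is compact, then $\pi(X)$ is an algebraic curve, and it has a single germ at each of its smooth points.
\end{proof}

For an analytic curve $C$, the Schwarz reflection in $C$ is $\phi\circ\eta\circ\phi^{-1}$, where $\phi^{-1}$ is the branch along $S$. Its lift to $X$ is thus a branch of the correspondence \eqref{corr_eq}. Unlike in \cite{LMM24}, we do not know yet that $X$ is a sphere, nor that $\phi$ is univalent on a side of $S$.

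\subsection{The conformal type of $X$}

Recall that $f$ is a \emph{Latt\`es map} if there are a complex torus $T$, an affine map $A:T\to T$, and a non-constant holomorphic map $\theta:T\to\hC$ with $\theta\circ A=f\circ\theta$. If some iterate of $f$ is a Latt\`es map, then so is $f$ (see \cite[\S\S 3--4]{Mil06b}).

We will use the following theorem of Ritt \cite{Rit22}. Let $L$ be a non-constant periodic meromorphic function on $\C$ with $L(mt)=f(L(t))$ for some $|m|>1$. Then $L$ is an elliptic function, or a M\"obius function of $e^{\alpha t}$ or of $\cos(\alpha t+\beta)$.

\begin{proposition}\label{type_prop}
In the setting of Proposition~\ref{model_prop}, suppose that $C$ meets $\J(f)$. Then $G$ has a repelling periodic point. If $f$ is not a Latt\`es map, then we can identify $X$ with $\hC$ so that $S=\Sone$ and $\eta(z)=1/\overline z$. In this case $\phi$ and $G$ are rational, and $\deg G=d$.
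\end{proposition}

\begin{proof}
We first observe that $G$ cannot be $1$-Lipschitz for a complete conformal metric on $X$. Otherwise, the iterates of $G$ would be equicontinuous on the $1$-neighborhood of $S$, which is forward invariant and relatively compact. Since $\phi$ is open and $f^{\circ n}\circ\phi=\phi\circ G^{\circ n}$, the iterates of $f$ would be equicontinuous at every point of $C$. This contradicts $C\cap\J(f)\neq\emptyset$.

By the Schwarz--Pick lemma, $X$ is therefore not hyperbolic. So $X$ is $\hC$, a torus, $\C$, or $\C^*$. The plane is excluded, since the fixed set of an antiholomorphic involution of $\C$ is a line, which cannot contain $S$.

If $X$ is compact, then comparing degrees in $\phi\circ G=f\circ\phi$ gives $\deg G=d\geq2$. So $G$ has a repelling periodic point. If $X$ is a torus, then $G$ is affine and $f$ is a Latt\`es map. If $X=\hC$, then $\eta$ has fixed points, so it is the reflection in a round circle, and this circle is $S$.

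Suppose finally that $X=\C^*$. An antiholomorphic automorphism of $\C^*$ has the form $a\overline z$ or $a/\overline z$. As $\eta$ fixes a Jordan curve, we may rescale so that $\eta(z)=1/\overline z$ and $S=\Sone$. By Lemma~\ref{growth_lem}, $G(z)=cz^m$ with $|c|=1$ and $m\in\Z\setminus\{0\}$. If $|m|=1$, then $G$ is an isometry of the metric $|dz/z|$, which we have excluded. So $|m|\geq2$, and $G$ has a repelling fixed point $z_0\in\Sone$.

The function $L(t)=\phi(z_0e^{it})$ has period $2\pi$ and satisfies $L(mt)=f(L(t))$. If $L$ is not elliptic, then Ritt's theorem shows that $\phi$ is a rational function. In that case $\pi\vert_X$ extends holomorphically to $\hC$. By the lifting property, $X$ is then contained in a compact connected subset of $\mathcal A$. This is impossible, as $X$ is a non-compact component of $\mathcal A$. Hence $L$ is elliptic. Multiplication by the integer $m$ descends to its period torus, so $f$ is a Latt\`es map.
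\end{proof}

\subsection{Latt\`es maps}

A Latt\`es map is the quotient of an affine map $t\mapsto\lambda t+b$ of a torus by a group of rotations of order $N\in\{2,3,4,6\}$, where $|\lambda|^2=d$ \cite[Theorem~3.1]{Mil06b}. The differential $(dt)^N$ descends to a meromorphic $N$-differential $q$ on $\hC$. Its poles have order less than $N$, and $f^*q=\lambda^Nq$. The \emph{flat metric} of $f$ is $|q|^{1/N}$. The Julia set of $f$ is the whole sphere.

\begin{proposition}\label{lattes_prop}
Let $f$ be a Latt\`es map, and let $C$ be a weakly analytic Jordan curve with $f(C)\subset C$. Then $C$ is a finite union of straight segments in the flat metric, and $f$ is not injective on $C$.
\end{proposition}

\begin{proof}
Consider the meromorphic $N$-differentials $\omega=\phi^*q$ and $\omega'=\overline{\eta^*\omega}$ on $X$. We have $G^*\omega=\lambda^N\omega$ and $G^*\omega'=\overline\lambda^N\omega'$. So the meromorphic function $R=\omega/\omega'$ satisfies $R\circ G=(\lambda/\overline\lambda)^NR$.

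In a linearizing coordinate at a repelling periodic point of $G$, this gives $R(\Lambda t)=cR(t)$ with $|\Lambda|>1=|c|$. Comparing Laurent coefficients, we see that $R$ is constant. For a vector $v$ tangent to $S$, we have $\omega'(v)=\overline{\omega(v)}$. Hence $\arg\omega(v)$ is locally constant on $S$, away from the finitely many zeros and poles of $\omega$ on $S$. This proves the first claim.

The flat length of $C$ is finite and positive, and $f$ multiplies lengths by $\sqrt d$. So $f$ cannot map $C$ injectively into itself.
\end{proof}

\section{Factoring the semiconjugacy}\label{factor_sec}

In this section, $\phi$ and $G$ are non-constant rational maps with $\phi\circ G=f\circ\phi$. Both propositions are versions of results of Pakovich \cite{Pak16}.

\begin{proposition}\label{factor_prop}
There are $n\geq1$ and rational maps $\psi,\chi,U,g$ such that
$$
\phi=\chi\circ\psi,\qquad \psi\circ G=g\circ\psi,\qquad \chi\circ g=f\circ\chi,
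$$
$$
G^{\circ n}=U\circ\psi,\qquad g^{\circ n}=\psi\circ U,
$$
and such that $g$ is injective on all but finitely many fibers of $\chi$.
\end{proposition}

\begin{proof}
The fields $K_n=\C(\phi,G^{\circ n})\subset\C(z)$ decrease with $n$. They all contain $\C(\phi)$, over which $\C(z)$ has finite degree. So $K_n=K_{n+1}$ for some $n\geq1$. By L\"uroth's theorem, $K_n=\C(\psi)$ for a rational map $\psi$. This gives $\chi$ and $U$ with $\phi=\chi\circ\psi$ and $G^{\circ n}=U\circ\psi$.

Composing the elements of $K_n$ with $G$, we get $\C(\psi\circ G)=\C(f\circ\phi,G^{\circ(n+1)})$. Hence
\begin{equation}\label{field_eq}
\C(\phi,\psi\circ G)=K_{n+1}=\C(\psi).
\end{equation}
In particular, $\psi\circ G=g\circ\psi$ for some rational $g$. The identities $\chi\circ g=f\circ\chi$ and $g^{\circ n}=\psi\circ U$ hold after composition on the right with the surjective map $\psi$, so they hold. Finally, \eqref{field_eq} says that $\chi$ and $g$ generate the field of all rational functions. So the map $(\chi,g)$ is injective outside a finite set.
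\end{proof}

\begin{proposition}\label{three_prop}
If $f$ is not a Latt\`es map, then $\chi$ has at most three critical values.
\end{proposition}

\begin{proof}
Let $k=\deg\chi$. Consider the $k$-tuples $(w_1,\dots,w_k)$ of distinct points with $\chi(w_1)=\dots=\chi(w_k)$. They form an unbranched covering of the complement of the critical values of $\chi$. Filling in the punctures gives a finite union $Z$ of compact Riemann surfaces, with a holomorphic map $p:Z\to\hC$. The symmetric group permutes the coordinates and acts transitively on the fibers of $p$. So the restriction of $p$ to each component of $Z$ is a Galois covering, and it factors through $\chi$.

Since $g$ is injective on almost every fiber of $\chi$, it acts coordinatewise on $Z$ outside a finite set. This action extends to a holomorphic map $\widehat g:Z\to Z$ with $p\circ\widehat g=f\circ p$. Some component $Z_0$ of $Z$ is periodic under $\widehat g$, say with period $m$. The map $\widehat g^{\circ m}:Z_0\to Z_0$ has degree $d^m\geq2$, so $Z_0$ has genus $0$ or $1$.

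In genus $1$, the map $f^{\circ m}$, and hence $f$, would be a Latt\`es map. So $Z_0$ is a sphere, and $p\vert_{Z_0}$ is the quotient by a finite group of M\"obius maps. Such a quotient has at most three critical values. They include the critical values of $\chi$.
\end{proof}

\section{Univalent restrictions and the measure of maximal entropy}\label{univalent_sec}

For a rational map $h$ of degree at least two, let $\mu_h$ be its measure of maximal entropy \cite{FLM83,Lyu83}. It is the unique non-atomic probability measure with $h^*\mu_h=(\deg h)\mu_h$. It is invariant and ergodic, and its support is $\J(h)$. Here the pullback of a measure $\mu$ by a rational map $\psi$ is given by
$$
\psi^*\mu(E)=\int\#\bigl(\psi^{-1}(w)\cap E\bigr)\,d\mu(w).
$$
If $\psi\circ G=g\circ\psi$, then uniqueness gives
\begin{equation}\label{pull_eq}
\mu_G=\frac{\psi^*\mu_g}{\deg\psi},\qquad\text{and so}\qquad \J(G)=\psi^{-1}(\J(g)).
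\end{equation}
If $G$ commutes with $\eta(z)=1/\overline z$, then uniqueness also shows that $\mu_G$ is $\eta$-invariant. In our situation, $\mu_G$ is thus preserved by both generators of the correspondence \eqref{corr_eq}.

\subsection{Invariant curves bisect the measure}

\begin{lemma}\label{bisect_lem}
Let $G$ be a rational map of degree at least two that commutes with $\eta$. Suppose that $\J(G)$ meets $\Sone$ but is not contained in it. Let $\psi$ and $g$ be rational maps with $\psi\circ G=g\circ\psi$, where $\psi$ is injective on $\Sone$ and has no critical point there. Then each side of $\psi(\Sone)$ has $\mu_g$-measure $1/2$.
\end{lemma}

\begin{proof}
Put $\Gamma=\psi(\Sone)$ and $k=\deg\psi$. The circle $\Sone$ is forward invariant under $G$, so by ergodicity $\mu_G(\Sone)\in\{0,1\}$. As it does not contain $\J(G)$, its measure is $0$. By symmetry $\mu_G(\D)=1/2$, and by \eqref{pull_eq} we have $\mu_g(\Gamma)=0$.

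Next we show that both sides of $\Gamma$ have positive measure. Let $V$ be a small $\eta$-symmetric disk around a point of $\J(G)\cap\Sone$. Some iterate of $G$ maps $\J(G)\cap V$ onto $\J(G)$. So $\J(G)\cap V$ is not contained in $\Sone$. By symmetry, $\J(G)$ meets both components of $V\setminus\Sone$. These two components are mapped by $\psi$ into different sides of $\Gamma$. Hence $\J(g)$ meets both sides.

By the argument principle, the number of $\psi$-preimages in $\D$, counted with multiplicity, is constant on each side of $\Gamma$, and the two constants differ by one. Say that it equals $a+1$ on the side $\Omega$ and $a$ on the other side. Then \eqref{pull_eq} gives
$$
\frac k2=k\,\mu_G(\D)=(a+1)\mu_g(\Omega)+a\bigl(1-\mu_g(\Omega)\bigr)=a+\mu_g(\Omega).
$$
So $2\mu_g(\Omega)$ is an integer. Since $0<\mu_g(\Omega)<1$, we conclude that $\mu_g(\Omega)=1/2$.
\end{proof}

\subsection{Finding a univalent restriction}

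\begin{lemma}\label{univalent_lem}
Let $\chi$ be a rational map with at most three critical values. Suppose that $\chi$ carries a Jordan curve $C_1$ homeomorphically onto a Jordan curve $C$, and has no critical point on $C_1$. Then $\chi$ maps some side of $C_1$ conformally onto a side of $C$.
\end{lemma}

\begin{proof}
One side $\Omega$ of $C$ contains at most one critical value of $\chi$. Therefore, each of the finitely many components of $\chi^{-1}(\Omega)$ is simply connected and has connected boundary. Choose such a component $\Omega_1$ whose boundary meets $C_1$.

The map $\chi$ is a local homeomorphism along $C_1$, and $\chi:C_1\to C$ is a homeomorphism. So $C_1$ is open and closed in $\chi^{-1}(C)$. As $\partial\Omega_1$ is a connected subset of $\chi^{-1}(C)$, it is contained in $C_1$. Since $\Omega_1$ is disjoint from $C_1$, it is a side of $C_1$.

A point of $C$ has a single preimage in $\overline{\Omega_1}$, and this preimage is not critical. So nearby points of $\Omega$ have a single preimage in $\Omega_1$, and the proper map $\chi:\Omega_1\to\Omega$ has degree one.
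\end{proof}

\begin{proposition}\label{chi_prop}
Suppose that $f$ is not a Latt\`es map. Let $C$ be an analytic Jordan curve that meets $\J(f)$ and satisfies $f(C)\subset C$. Let $\phi$ and $G$ be the rational maps of Proposition~\ref{type_prop}, and write $\phi=\chi\circ\psi$ as in Proposition~\ref{factor_prop}. Then $\chi$ is a M\"obius map.
\end{proposition}

\begin{proof}
We may assume that $\deg\phi\geq2$. The set $\J(G)=\phi^{-1}(\J(f))$ meets $\Sone$, because $C$ meets $\J(f)$. It is not contained in $\Sone$, because all but finitely many points of $\J(f)$ have at least two preimages under $\phi$, and at most one of them lies on $\Sone$.

The map $\phi$ is injective on $\Sone$ and has no critical point there. So the same is true of $\psi$ on $\Sone$, and of $\chi$ on the Jordan curve $C_1=\psi(\Sone)$. We apply Lemma~\ref{bisect_lem} to both $\phi$ and $\psi$. It shows that each side of $C$ has $\mu_f$-measure $1/2$, and that each side of $C_1$ has $\mu_g$-measure $1/2$.

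By Proposition~\ref{three_prop} and Lemma~\ref{univalent_lem}, $\chi$ maps a side $\Omega_1$ of $C_1$ conformally onto a side $\Omega$ of $C$. Applying \eqref{pull_eq} to $\chi\circ g=f\circ\chi$, we get
$$
\frac12=\mu_g(\Omega_1)=\frac{\mu_f(\Omega)}{\deg\chi}=\frac1{2\deg\chi}.
$$
Hence $\deg\chi=1$.
\end{proof}

\begin{remark}
When $\psi$ is a M\"obius map, Lemma~\ref{univalent_lem} says that $\phi$ is univalent on a side of $\Sone$. Then $\Omega$ is a quadrature domain, and \eqref{corr_eq} is one of the correspondences of \cite[\S 2]{LMM24}. If $k=\deg\phi$, the Schwarz reflection of $\Omega$ covers $\Omega$ with degree $k-1$ and the other side with degree $k$ \cite[Proposition~2.1]{LMM24}. It also preserves $\mu_f$ locally. The computation above is equivalent to the resulting identity $\frac12=\frac{k-1}2+\frac k2$.
\end{remark}

\section{The invertible case and proofs of the main theorems}\label{proofs_sec}

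\subsection{Homeomorphisms of the circle}

The permutation argument in the next proof is due to M\"uller \cite{Mul15}.

\begin{proposition}\label{psi_prop}
Suppose that $f$ maps a weakly analytic Jordan curve $C$ homeomorphically onto itself, and that $C$ meets $\J(f)$. Then $f$ is not a Latt\`es map. Moreover, if $\phi$ is the rational map of Proposition~\ref{type_prop}, then its factor $\psi$ from Proposition~\ref{factor_prop} is a M\"obius map.
\end{proposition}

\begin{proof}
The first claim follows from Proposition~\ref{lattes_prop}. The map $H=G^{\circ n}=U\circ\psi$ commutes with $\eta$ and restricts to a homeomorphism of $\Sone$. Choose $t\in\Sone$ that is not a critical value of $H$, and such that $(\phi,\overline{\phi\circ\eta})$ is injective on the fiber $\Phi=H^{-1}(t)$. This is possible by Proposition~\ref{model_prop}(3).

The monodromy group $M$ of $H$ acts transitively on $\Phi$, and it permutes the fibers of $\psi\vert_\Phi$. The involution $\tau=\eta\vert_\Phi$ normalizes $M$, because $\eta$ commutes with $H$ and fixes $t$. It has exactly one fixed point, namely the unique point $x$ of $\Phi\cap\Sone$. Let $B=\psi^{-1}(\psi(x))\subset\Phi$. This set has $\deg\psi$ elements.

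Let $y\in B$. We claim that $\tau y\in B$. Choose $h\in M$ with $hx=y$. Then $\tau'=h\tau h^{-1}$ is an involution whose only fixed point is $y$. The permutation $\rho=\tau'\tau$ lies in $M$ and satisfies $\tau\rho\tau=\rho^{-1}$. The orbit $O=\{\rho^jx:j\in\Z\}$ is therefore invariant under $\tau$, and hence under $\tau'=\rho\tau$.

As $\tau$ has exactly one fixed point in $O$, the cardinality of $O$ is odd. So $\tau'$ also has a fixed point in $O$. This means that $y=\rho^jx$ for some $j$. Since $\rho^j\in M$ sends a point of $B$ into $B$, it preserves $B$. Hence $\tau y=\rho^{-j}x\in B$, as claimed.

The map $\phi=\chi\circ\psi$ is constant on $B$. Therefore $\phi(y)=\phi(x)$ and $\phi(\eta(y))=\phi(x)=\phi(\eta(x))$. By the choice of $t$, this forces $y=x$. So $\deg\psi=1$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thmB}]
If $f$ is a Latt\`es map, then (2) holds by Proposition~\ref{lattes_prop}. Otherwise $\chi$ is a M\"obius map, by Proposition~\ref{chi_prop}. Replacing $\psi$ with $\chi\circ\psi$ in Proposition~\ref{factor_prop}, we may assume that $\psi=\phi$ and $g=f$. Then $f^{\circ n}=\phi\circ U$, and $U\circ\phi=G^{\circ n}$ preserves $\Sone$. By Proposition~\ref{model_prop}(2), $\phi$ carries $\Sone$ diffeomorphically onto $C$.
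\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
If $C$ misses $\J(f)$, then it is a rotation curve by Lemma~\ref{fatou_lem}. Otherwise, Proposition~\ref{psi_prop} shows that $f$ is not a Latt\`es map and that $\psi$ is a M\"obius map. By Proposition~\ref{chi_prop}, so is $\chi$. Hence $C=\chi(\psi(\Sone))$ is a round circle. Applying this to the iterates of $f$, we see that every analytic degenerate Herman ring is round.

Such a circle $C$ contains no periodic point. Indeed, suppose that it does. Then some iterate $h$ of $f$ is an orientation-preserving homeomorphism of $C$ with a finite non-empty set of fixed points. The orbit of any other point of $C$ converges to one of these, say $p$, without landing on it. So $0\leq h'(p)\leq1$. The orbit then lies in an attracting or parabolic basin, contrary to $C\subset\J(f)$.

Now let $C$ and $C'$ be two distinct analytic degenerate Herman rings. Choose an iterate $h$ of $f$ that preserves both. If the two circles meet, then $C\cap C'$ is a finite forward invariant set, and so contains a periodic point. Hence they are disjoint. The reflections in $C$ and $C'$ commute with $h$, by the identity theorem. Their composition is a M\"obius map of infinite order that commutes with $h$. It permutes the finite set of fixed points of each iterate of $h$. This is impossible, because some iterate has at least three fixed points.
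\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
By Lemma~\ref{fatou_lem}, we may assume that $C$ meets $\J(f)$. Let $\gamma$ be an injective analytic parametrization of an open subarc of $C$. Since $f\vert_C$ is conjugate to an irrational rotation, the forward images of this subarc cover $C$. They are parametrized by the injective real-analytic maps $f^{\circ j}\circ\gamma$. So $C$ is weakly analytic.

By Proposition~\ref{psi_prop}, Proposition~\ref{factor_prop} holds with $\psi=\mathrm{id}$, $\chi=\phi$ and $g=G$. Thus $G$ is injective on all but finitely many fibers of $\phi$. Let $x$ be a critical point of $\phi$. Arbitrarily close to $x$, there are points $y\neq y'$ with $\phi(y)=\phi(y')$ and $G(y)\neq G(y')$. Since $\phi(G(y))=\phi(G(y'))$, the map $\phi$ is not locally injective at $G(x)$.

The critical points of $\phi$ on $\Sone$ therefore form a finite set that is forward invariant under $G$. As $G\vert_{\Sone}$ has no periodic point, this set is empty. Hence $C=\phi(\Sone)$ is analytic, and Theorem~\ref{thmA} applies.
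\end{proof}

\appendix

\section{Self-maps of the punctured plane}\label{growth_app}

The following lemma is a variant for $\C^*$ of classical growth estimates for compositions (compare \cite{Clu70}).

\begin{lemma}\label{growth_lem}
Let $G:\C^*\to\C^*$ be holomorphic with $G(\Sone)\subset\Sone$. Suppose that $\phi\circ G=f\circ\phi$ for some non-constant meromorphic function $\phi$ on $\C^*$. Then $G(z)=cz^m$ with $|c|=1$ and $m\in\Z$.
\end{lemma}

\begin{proof}
Write $G(z)=z^me^{h(z)}$ with $h(z)=\sum_{j\in\Z}h_jz^j$, and suppose that $h$ is not constant. Since $\operatorname{Re}h=0$ on $\Sone$, we have $h_{-j}=-\overline{h_j}$. So $h_j\neq0$ for some $j\geq1$.

On the circle $|z|=r$, the function $u=\log|G|$ has mean $m\log r$, and its $j$-th Fourier coefficient has modulus $|h_j|(r^j-r^{-j})/2$ for $r>1$. Hence the positive and negative parts of $u$ both have mean at least $\delta r$, for some $\delta>0$ and all large $r$. In particular,
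\begin{equation}\label{osc_eq}
\max_{|z|=r}u\geq\delta r,\qquad \min_{|z|=r}u\leq-\delta r.
\end{equation}

Let $A_r=\{1/(2r)<|z|<2r\}$, and fix an integer $K\geq1$. We claim that, for large $r$, every point of $A_r$ has at least $K$ preimages under $G$ in $A_r$.

Otherwise, there are $r_i\to\infty$ and $w_i\in A_{r_i}$ such that $H_i(z)=G(r_iz)/w_i$ takes the value $1$ at fewer than $K$ points of $\{1/2<|z|<2\}$. On any disk in this annulus, a $K$-th root of $H_i$ omits $0$, $\infty$, and some $K$-th root of unity. For a suitable choice of the root, it omits $1$. By Montel's theorem, $\{H_i\}$ is a normal family. By Hurwitz's theorem, each limit is identically $0$, identically $\infty$, or holomorphic and zero-free. But $\bigl|\log|w_i|\bigr|\leq\log(2r_i)$, so \eqref{osc_eq} gives $\max_{\Sone}|H_i|\to\infty$ and $\min_{\Sone}|H_i|\to0$. This rules out all three possibilities and proves the claim.

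Let $a(r)\in(0,\infty)$ be the spherical area of $\phi(A_r)$, counted with multiplicity. By the claim, the corresponding area for $\phi\circ G$ is at least $Ka(r)$ when $r$ is large. The area for $f\circ\phi$ is at most $\Lambda^2a(r)$, where $\Lambda$ is the Lipschitz constant of $f$ in the spherical metric. Taking $K>\Lambda^2$ gives a contradiction.
\end{proof}

\end{document}
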